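# Area law and finiteness of the canonical entanglement entropy in quantum field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Longo and Xu defined entanglement entropy in quantum field theory as the vacuum entropy of the canonical type I factor between two nested local algebras. They conjectured that it is finite under modular nuclearity, and that it obeys an area law. We prove the first conjecture. We prove the area law, as matching upper and lower bounds, for every conformal theory in any dimension whose partition function obeys a Stefan–Boltzmann bound. The same area law holds for the vacuum mutual information. We also bound the canonical entropy of a conformal theory by a universal expression in its mutual information.

## 1. Introduction

Let $\mathcal A$ be a local net of von Neumann algebras on $d$-dimensional Minkowski space, with vacuum $\Omega\in\mathcal H$ and the Reeh–Schlieder property. Let $O_r$ be the double cone over the time-zero ball of radius $r$. If $\mathcal A(O_r)\subset\mathcal A(O_R)$ is split, there is a canonical intermediate type I factor $\mathcal F$ [DL]. We study two quantities:

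- $S(r,R)$, the von Neumann entropy of the vacuum on $\mathcal F$ [LX], called reflected entropy in [DF];
- $I(r,R)$, the vacuum mutual information of $\mathcal A(O_r)$ and $\mathcal A(O_R)'$.

Longo and Xu [LX, §4] made two conjectures. The first is that $S(r,R)$ is finite under **modular nuclearity** [BDL1]. This is the condition that for all $r<R$ the map
$$\mathcal A(O_r)\ni x\mapsto\Delta_{\mathcal A(O_R)}^{1/4}x\Omega\in\mathcal H$$
is nuclear. The second is that the divergence of $S(r,R)$ as $r\to R$ is proportional to the area of the sphere.

### Previous results

Finiteness of $S$ was proved for free chiral fermions in [LX]. Panebianco and Wegener [PW] extended this to subnets, including the $U(1)$ current and the $SU(n)$ loop group nets. They also proved $I<\infty$ under the stronger condition of modular $p$-nuclearity, $p<1$. Since $I\le S$, this does not bound $S$. Bueno and Casini [BC] computed $S$ numerically for free fields.

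Hollands and Sanders [HS] proved lower bounds of area type. For conformal theories they bounded the relative entropy of entanglement by a partition function. In higher dimensions, the best general upper bound on $I$ known to me is
$$I(r,R)\le\log\operatorname{Tr}(r/R)^{2H},$$
where $H$ is the conformal Hamiltonian. It was derived with path integrals by Jia [Ji], improving a bound of Ceyhan and Faulkner. It grows like $(R-r)^{-(d-1)}$, a volume law. For chiral nets much more is known about $I$; see [LX2, Xu, KF, MI].

### New results

A *conformal net* in dimension $d\ge2$ is a local net covariant under a positive-energy representation of the universal cover of the conformal group, with a unique cyclic vacuum and $\dim\mathcal H>1$, as in [BGL]. By $d=1$ we mean a local Möbius covariant net, with $O_r=(-r,r)$. No stress tensor is assumed. Put
$$Z(\beta)=\operatorname{Tr}e^{-\beta H}.$$

**Theorem A (area law).** *Let $\mathcal A$ be a conformal net and $n=\max(d-1,1)$. Suppose that*
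$$\log Z(\beta)\le b\,\beta^{-n}\qquad(0<\beta\le1).\tag{1.1}$$
*Then for $\frac9{10}R\le r<R$,*
$$c\,\Lambda\le I(r,R)\le S(r,R)\le C_d\,b\,\Lambda,\qquad
\Lambda=\begin{cases}\left(\dfrac R{R-r}\right)^{d-2},&d\ge3,\\[3mm] \log\dfrac R{R-r},&d\le2.\end{cases}$$
*Here $C_d$ depends only on $d$, and $c>0$ depends on the net. For $d\le2$ we also have $S-I\le C_d\,b$.*

Condition (1.1) is the Stefan–Boltzmann bound on the free energy. For example, it holds for the free massless scalar in $d\ge3$, whose one-particle levels $l+d/2-1$ have multiplicity $O((1+l)^{d-2})$.

In a conformal net, $S$ and $I$ depend only on $\varepsilon=\log(R/r)$. We write them as $S(\varepsilon)$ and $I(\varepsilon)$.

**Theorem B (comparison).** *In every split conformal net with $I(\varepsilon/2)<\infty$,*
$$0\le S(\varepsilon)-I(\varepsilon)\le\big(5+4e^{\varepsilon/2}\big)\big(I(\varepsilon/2)-I(\varepsilon)\big).$$
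*If $Z(\beta)<\infty$ for all $\beta>0$, then the net is split and $S(\varepsilon)<\infty$ for all $\varepsilon>0$.*

The trace class condition holds for every diffeomorphism covariant chiral net [TC, Theorem B]. So all these nets have finite canonical entropy. Also, whenever $I=\frac c3\log\frac1\varepsilon+O(1)$ with $c$ the central charge, as for the chiral nets in [LX2, Xu], Theorem B gives $S=\frac c3\log\frac1\varepsilon+O(1)$.

**Theorem C (finiteness).** *In every net satisfying modular nuclearity, $S(r,R)<\infty$ for all $r<R$.*

Theorem C uses no symmetry and no $p$-nuclearity with $p<1$. I do not prove an area law for non-conformal theories, nor that $S/\Lambda$ converges.

### Method

The entropy $S$ is the entanglement of the canonical purification of the two-region state. We bound the *energy* of this purification by the rate at which $I$ changes. A Bekenstein-type inequality then gives Theorem B.

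For Theorem A we reflect the purification repeatedly, in the spirit of chessboard estimates [FL]. Each reflection doubles the energy and the entropy, up to controlled errors. We apply the Gibbs principle only after packing about $1/\varepsilon$ copies into the system. This gains the factor $\varepsilon$ between a volume law and an area law.

Theorem C is proved independently, by polynomial approximation of a square root.

## 2. Preliminaries

Hilbert spaces are separable, and inner products are linear in the second variable. We use Haagerup's $L^p$ notation for modular theory (see [Ta, HJX]).

Normal functionals on $M$ are elements of $L^1(M)$. The standard form is $L^2(M)$, with $J\eta=\eta^*$, and $\varphi^{1/2}$ is the representative of $\varphi\ge0$ in the natural cone. A vector $\eta$ induces $\eta\eta^*$ on $M$ and $\eta^*\eta$ on $M'\cong M^{\rm op}$. We have $\Delta_{\varphi,\chi}^{is}\eta=\varphi^{is}\eta\chi^{-is}$, with powers taken on supports.

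If $\eta$ is a unit vector fixed by the support of a state $\varphi$, Araki's relative entropy is
$$D(\eta\eta^*\|\varphi)=-\langle\eta,\log\Delta_{\varphi,\eta^*\eta}\,\eta\rangle.\tag{2.1}$$
The positive part of this logarithm always has finite expectation. We use the standard properties of $D$ [OP] and the following facts.

- $\|\varphi^{1/2}-\chi^{1/2}\|^2\le\|\varphi-\chi\|$ (Powers–Størmer).
- If $\sigma$ is faithful and $\pm\varphi\le\kappa\sigma$, then $\varphi=\sigma^{1/2}x\sigma^{1/2}$ for a unique $x=x^*\in M$, and $\|x\|\le\kappa$. This correspondence is an order isomorphism.
- Let $\Phi:N\to M$ be completely positive, with $\Phi(1)\le1$ and $\sigma\circ\Phi\le\sigma_0$ for faithful normal states $\sigma,\sigma_0$. Then
$$T_\Phi(\sigma_0^{1/4}x\sigma_0^{1/4})=\sigma^{1/4}\Phi(x)\sigma^{1/4}\tag{2.2}$$
defines a contraction $L^2(N)\to L^2(M)$ [HJX, Theorem 5.1]. It preserves the natural cones, as do its matrix amplifications.

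For a unit vector $\psi\in\mathcal H\otimes\mathcal K$, let $\mathsf S(\psi)$ be the entropy of either reduced density matrix. For a normal state $\varphi$ on $A\bar\otimes B$, let $I(\varphi)=D(\varphi\|\varphi_A\otimes\varphi_B)$.

Take $A=\mathcal A(O_r)$, $B=\mathcal A(O_R)'$ and $\varphi(a\otimes b)=\langle\Omega,ab\Omega\rangle$. The unitary $ab\Omega\mapsto(a\otimes b)\varphi^{1/2}$ carries $\mathcal F$ onto $B(L^2(A))\otimes1$ [DL]. Hence
$$S(r,R)=\mathsf S(\varphi^{1/2}),\qquad \varphi^{1/2}\in L^2(A)\otimes L^2(B).\tag{2.3}$$

The following inequality is standard; compare [AY, Ci].

**Lemma 2.1.** *Let $T$ be bounded on $L^2(M)$, and suppose its $2\times2$ amplification preserves the natural cone. Then*
$$2\operatorname{Re}\langle\eta,T\zeta\rangle\le\langle|\eta^*|,T|\zeta^*|\rangle+\langle|\eta|,T|\zeta|\rangle .$$

*Proof.* The matrices
$$\begin{pmatrix}|\eta^*|&-\eta\\-\eta^*&|\eta|\end{pmatrix},\qquad\begin{pmatrix}|\zeta^*|&\zeta\\ \zeta^*&|\zeta|\end{pmatrix}$$
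are positive. Apply $T$ entrywise to the second. Its inner product with the first is then nonnegative, and $T$ commutes with the adjoint. ∎

Taking $T=1$ gives
$$\|(\eta\eta^*)^{1/2}-(\zeta\zeta^*)^{1/2}\|^2\le2\|\eta-\zeta\|^2.\tag{2.4}$$

Say that unit vectors $\psi_s$ have *slope* $a\in\mathbb R$ at a unit vector $\psi$ if $\langle\psi,\psi_s\rangle=1+ias+o(s)$ as $s\to0$. For example, $e^{isX}\psi$ has slope $\langle X\rangle_\psi$ when $\langle|X|\rangle_\psi<\infty$. A family with a slope satisfies $\|\psi_s-\psi\|^2=o(s)$. So two families with slopes $a,a'$ at $\psi$ satisfy
$$\langle\psi_s,\psi'_s\rangle=1+i(a'-a)s+o(s).\tag{2.5}$$

## 3. Entropy inequalities

Let $N$ act in standard form on $\mathcal H$. Let $\psi\in\mathcal H\otimes\mathcal K$ be a unit vector with reduced state $\rho$ on $\mathcal K$. Write $[\psi]$ for its state on $N\bar\otimes B(\mathcal K)$, and put $I_\psi(N)=I([\psi])$.

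Let $\psi^{(m)}$ be the normalized sum of the first $m$ Schmidt terms. Let $q_m$ be their total weight and $\rho^{(m)}$ the corresponding reduced state. Pinching $\mathcal K$ by the support of $\rho^{(m)}$ and using monotonicity gives
$$q_m\,D([\psi^{(m)}]\|\varphi\otimes\rho^{(m)})\le D([\psi]\|\varphi\otimes\rho)\tag{3.1}$$
for every normal state $\varphi$ on $N$. Also $\mathsf S(\psi^{(m)})\to\mathsf S(\psi)$.

Parts (a) and (b) below are familiar for matrices [DF]. Part (c) is a version of Casini's Bekenstein bound [Ca].

**Lemma 3.1.**

(a) $I_\psi(N)+I_\psi(N')=2\,\mathsf S(\psi)$.

(b) $I(\varphi)\le\mathsf S(\varphi^{1/2})$ *for every normal state $\varphi$ on $A\bar\otimes B$.*

(c) *Let $\omega$ be a faithful normal state on $N$ with modular operator $\Delta$. If $\psi$ has finite Schmidt rank and $\langle|\log\Delta|\otimes1\rangle_\psi<\infty$, then*
$$\mathsf S(\psi)\le D([\psi]\|\omega\otimes\rho)+\langle\log\Delta\otimes1\rangle_\psi .$$

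*Proof.* First let $\psi=\sum_{i\le m}\psi_i\otimes e_i$ be a finite Schmidt decomposition, with $e_i$ orthonormal. Regard $\psi$ as a column in $L^2(N\otimes M_m(\mathbb C))$, and put $\chi=\sum\psi_i^*\psi_i$. If the support of $\varphi$ fixes each $\psi_i$, then (2.1) gives
$$D([\psi]\|\varphi\otimes\rho)=\mathsf S(\psi)-\sum_i\langle\psi_i,\log\Delta_{\varphi,\chi}\,\psi_i\rangle.\tag{3.2}$$

(a) Take $\varphi=\sum\psi_i\psi_i^*$. Interchanging $N$ and $N'$ replaces $\log\Delta_{\varphi,\chi}$ by its negative. So both its positive and negative parts have finite expectation, and adding the two identities proves (a) in finite rank.

In general, (3.1) gives $q_mI_{\psi^{(m)}}(N)\le I_\psi(N)$. With lower semicontinuity this yields $I_{\psi^{(m)}}(N)\to I_\psi(N)$. The same holds for $N'$.

(b) The vector $\psi=\varphi^{1/2}$ is fixed by $J_A\otimes J_B$. Hence $I_\psi(A)=I_\psi(A')$, and both equal $\mathsf S(\psi)$ by (a). Monotonicity gives $I(\varphi)\le I_\psi(A)$.

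(c) We may assume the relative entropy is finite. Then $a=\langle\log\Delta_{\omega,\chi}\otimes1\rangle_\psi$ converges absolutely. Put $a'=\langle\log\Delta\otimes1\rangle_\psi$. By (3.2) it suffices to show $a\le a'$.

Let $\mu$ be the spectral measure of $\log\Delta_{\omega,\chi}$ in the vector $\chi^{1/2}$. It is a probability measure with $\int e^u\,d\mu\le1$. By (2.5),
$$\int e^{-isu}d\mu=\operatorname{tr}(\chi^{1+is}\omega^{-is})
=\sum_i\langle\omega^{is}\psi_i\chi^{-is},\omega^{is}\psi_i\omega^{-is}\rangle=1+i(a'-a)s+o(s).$$
If a characteristic function has derivative $iv$ at $0$, the symmetrically truncated means converge to $v$ [Pi]. Therefore
$$a-a'=\lim_k\int_{-k}^ku\,d\mu\le\lim_k\int_{-k}^k(e^u-1)\,d\mu\le0.\qquad∎$$

The next lemma is a quantitative form of monotonicity. Related bounds for the entropy production of Markov semigroups on $B(\mathcal H)$ appear in [EP1, EP2]. Analytic vectors like the one below are used in [CF, FHSW].

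**Lemma 3.2.** *Let $\alpha:N\to M$ be a normal unital embedding. Let $\rho,\sigma$ be faithful normal states on $M$ with $D(\rho\|\sigma)<\infty$. Put $\rho_0=\rho\circ\alpha$ and $\sigma_0=\sigma\circ\alpha$. Then*
$$\lambda:=D(\rho\|\sigma)-D(\rho_0\|\sigma_0)\ \ge\ \frac\pi2\Big(1-\langle\rho^{1/2},T_\alpha\rho_0^{1/2}\rangle\Big).$$

*Proof.* Let $\tau$ be a faithful state on $N$ dominated by a multiple of $\sigma_0$. The cocycle $\tau^z\sigma_0^{-z}\in N$ is then bounded and weakly continuous on $0\le\operatorname{Re}z\le\frac12$, and analytic inside. Put
$$\Gamma(z)=\alpha(\tau^z\sigma_0^{-z})\,\sigma^z\rho^{1/2-z}\in L^2(M).$$
On $\operatorname{Re}z=0$ this is a unit vector. On $\operatorname{Re}z=\frac12$, writing $w=\tau^z\sigma_0^{-z}$, its squared norm is $\sigma_0(w^*w)=\tau(1)=1$. Hence $\|\Gamma\|\le1$ throughout, and $\Gamma$ is norm continuous up to the boundary.

The function $g_\tau(z)=\langle\Gamma(\bar z/2),\Gamma(z/2)\rangle$ is analytic on $0<\operatorname{Re}z<1$. It satisfies $|g_\tau|\le1$ and
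$$g_\tau(\tfrac12)=\|\Gamma(\tfrac14)\|^2=\langle\rho^{1/2},T_\alpha\tau^{1/2}\rangle .$$

Let $\tau\to\rho_0$ in norm along a sequence of such states. The cocycles converge strongly on the imaginary axis. Pass to a subsequence along which the boundary values of $g_\tau$ converge weak$^*$. By the Poisson formula, the limit is an analytic function $g$ with $|g|\le1$, continuous up to the imaginary axis, and
$$g(\tfrac12)=\langle\rho^{1/2},T_\alpha\rho_0^{1/2}\rangle,\qquad g(is)=\langle\gamma_{-s/2},\gamma_{s/2}\rangle .$$
Here $\gamma_s=\alpha(v_s)^*u_s\rho^{1/2}$, with $u_s=\sigma^{is}\rho^{-is}$ and $v_s=\sigma_0^{is}\rho_0^{-is}$.

At $\rho^{1/2}$, the families $u_s\rho^{1/2}$ and $\alpha(v_s)\rho^{1/2}$ have slopes $-D(\rho\|\sigma)$ and $-D(\rho_0\|\sigma_0)$. By (2.5), $\gamma_s$ has slope $-\lambda$. A second use of (2.5) gives $g(is)=1-i\lambda s+o(s)$.

Consider $f(z)=(1-g(z))/z$ on the half-disc $|z|<\frac12$, $\operatorname{Re}z>0$. It is $O(1/|z|)$, it is bounded on the boundary, and it tends to $\lambda$ at $0$ along the boundary. By the Phragmén–Lindelöf and Lindelöf theorems, $f$ is bounded and $f(x)\to\lambda$ as $x\downarrow0$.

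Finally, $h=\operatorname{Re}(1-g)$ is nonnegative and harmonic. The map $\tan(\pi z/2)$ sends the strip onto the right half-plane, and sends $\frac12$ to $1$. Harnack's inequality gives
$$h(x)\ge\tan(\pi x/2)\,h(\tfrac12)\qquad(0<x<\tfrac12).$$
Divide by $x$ and let $x\downarrow0$. ∎

## 4. The energy of the canonical purification

### 4.1 Conformal structure

Let $\mathcal A$ be a conformal net with vacuum state $\omega$. Let $V(t)$ implement dilation by $e^{-t}$, and put
$$\alpha_t=\operatorname{Ad}V(t),\qquad M_t=\mathcal A(O_{e^{-t}}),\qquad M=M_0 .$$
The $M_t$ are type III factors and decrease in $t$. Let $\Delta_t$ be their vacuum modular operators. Let $\Delta=\Delta_0$, and let $J$ be the modular conjugation of $M$. We identify $\mathcal H$ with $L^2(M)$.

Let $P,\check P\ge0$ generate time translations and the corresponding special conformal transformations, so that $H=\frac12(P+\check P)$. With $V$ they generate a positive-energy representation of the universal cover of $SL(2,\mathbb R)$. In such a representation every generator $X$ satisfies $|X|\le C_X(H+1)$. So the following relations make sense on the form domain of $H$, which is invariant under $V$.

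The conformal Bisognano–Wichmann theorem [BGL] gives $\log\Delta_t=\pi(e^t\check P-e^{-t}P)$ and $JV(t)J=V(-t)$. Also $V(t)HV(t)^*=\frac12(e^{-t}P+e^t\check P)$. Thus
$$JM_tJ=M_{-t}',\qquad V(t)^*HV(t)\le e^{|t|}H,\tag{4.1}$$
$$\log\Delta_t=\cosh t\,\log\Delta+2\pi\sinh t\;H.\tag{4.2}$$
We also use the identity of Buchholz, D'Antoni and Longo [BDL2, §3] for these representations:
$$\Delta^{1/4}V(t)x\Omega=e^{-tH}\Delta^{1/4}x\Omega\qquad(x\in M,\ t\ge0).\tag{4.3}$$
In the notation (2.2), this says $T_{\alpha_t}=e^{-tH}$.

Define
$$\omega_\varepsilon(x\otimes y)=\omega(\alpha_\varepsilon(x)y)\qquad(x\in M,\ y\in M').$$
In a split net this is a normal state on $M\bar\otimes M'$. It is faithful by Reeh–Schlieder, and both its marginals are the vacuum. Put $\xi_\varepsilon=\omega_\varepsilon^{1/2}\in\mathcal H\otimes\mathcal H$. Then
$$I(\varepsilon)=D(\omega_\varepsilon\|\omega\otimes\omega),\qquad S(\varepsilon)=\mathsf S(\xi_\varepsilon),$$
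and $I$ is nonincreasing. We first give an operator-algebraic proof of Jia's bound.

**Lemma 4.1.** *If $Z(2\varepsilon)<\infty$, then $M_\varepsilon\subset M$ is split and $I(\varepsilon)\le\log Z(2\varepsilon)$.*

*Proof.* By (4.3),
$$\omega_\varepsilon(x\otimes y)=\langle J\Delta^{-1/4}y\Omega,\,e^{-\varepsilon H}\Delta^{1/4}x\Omega\rangle .$$
This is a Hilbert–Schmidt bilinear form in $\Delta^{1/4}x\Omega$ and $\Delta^{-1/4}y\Omega$. So, with $\sigma=\omega\otimes\omega$, we have $\omega_\varepsilon=\sigma^{1/4}\zeta\sigma^{1/4}$ for a vector $\zeta$ with $\|\zeta\|^2=Z(2\varepsilon)$.

In particular $\omega_\varepsilon$ is normal. Its GNS representation identifies the factor $M\bar\otimes M'$ with $M_\varepsilon\vee M'$, which is the split property. Finally, $\log\|\zeta\|^2$ is the sandwiched Rényi divergence of order two, and this dominates the relative entropy [Je]. ∎

From now until the end of Section 5 the net is split. For a unit vector $\psi\in\mathcal H\otimes\mathcal K$ put
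$$\mathcal E(\psi)=\langle H\otimes1\rangle_\psi\in[0,\infty],\qquad E(\varepsilon)=\mathcal E(\xi_\varepsilon).$$
We say $\psi$ is *vacuum on $N$* if it induces $\omega$ on $N\otimes1$.

**Lemma 4.2.** *For any von Neumann algebra $B$ and unit vector $\psi\in L^2(M\bar\otimes B)=\mathcal H\otimes L^2(B)$,*
$$\mathcal E\big((\psi\psi^*)^{1/2}\big)\le2\,\mathcal E(\psi).$$

*Proof.* The operator $T=e^{-tH}\otimes1=T_{\alpha_t\otimes\mathrm{id}}$ satisfies the hypothesis of Lemma 2.1, and $T\le1$. Therefore
$$\langle|\psi^*|,(1-T)|\psi^*|\rangle\le2\langle\psi,(1-T)\psi\rangle .$$
Divide by $t$ and let $t\downarrow0$. ∎

**Lemma 4.3.** *Let $t>0$. If $\psi$ is vacuum on $M_a$, then $I_\psi(M_{a+t})\le I(t)$. If $\psi$ is vacuum on $M_a'$, then $I_\psi(M_{a-t}')\le I(t)$.*

*Proof.* In the first case, $Wx\Omega=(x\otimes1)\psi$ for $x\in M_a$ defines an isometry intertwining $M_a$. So $\Phi(y)=W^*(1\otimes y)W$ is a normal unital completely positive map $B(\mathcal K)\to M_a'$, and
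$$\langle\psi,(x\otimes y)\psi\rangle=\omega(x\Phi(y))\qquad(x\in M_a).$$
By monotonicity, $I_\psi(M_{a+t})$ is at most the vacuum mutual information of $M_{a+t}$ and $M_a'$, which is $I(t)$. The second case is the same with $M_a$ and $M_a'$ interchanged. ∎

### 4.2 The energy bound

The next estimate is motivated by Wall's formula for the shape derivative of relative entropy, proved in [CF], and by the energy shock of canonical purifications [PS]; see also [KF]. It does not assume that a purification of finite energy exists.

**Proposition 4.4.** *If $I(\varepsilon/2)<\infty$, then*
$$E(\varepsilon)\le\frac4\pi\cdot\frac{I(\varepsilon/2)-I(\varepsilon)}{1-e^{-\varepsilon/2}}.$$

*Proof.* Let $a\in[\varepsilon/2,\varepsilon]$. Apply Lemma 3.2 with $\rho=\omega_a$, $\sigma=\omega\otimes\omega$ and $\alpha=\alpha_t\otimes\mathrm{id}$. Then $\rho_0=\omega_{a+t}$, $\sigma_0=\sigma$ and $T_\alpha=e^{-tH}\otimes1$. By Cauchy–Schwarz and $1-x\ge\frac12(1-x^2)$,
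$$I(a)-I(a+t)\ge\frac\pi2\big(1-\|(e^{-tH}\otimes1)\xi_a\|\big)\ge\frac\pi4\big\langle(1-e^{-2tH})\otimes1\big\rangle_{\xi_a}.$$
Hence $-I'(a)\ge\frac\pi2E(a)$ wherever $I$ is differentiable, which is almost everywhere.

The vector $(V(\varepsilon-a)^*\otimes1)\xi_a$ induces $\omega_\varepsilon$. By Lemma 4.2 and (4.1), $E(\varepsilon)\le2e^{\varepsilon-a}E(a)$. Thus
$$-I'(a)\ge\frac\pi4e^{a-\varepsilon}E(\varepsilon)$$
for almost every $a$. Integrate, using $\int_{\varepsilon/2}^\varepsilon(-I')\le I(\varepsilon/2)-I(\varepsilon)$. ∎

### 4.3 Proof of Theorem B

The lower bound is Lemma 3.1(b). For the upper bound put $t=\varepsilon/2$ and $\xi=\xi_\varepsilon$.

By Proposition 4.4, $\xi$ has finite energy. Its Schmidt truncations $\xi^{(m)}$ are obtained by projections on the second tensor factor. So they converge to $\xi$ in the form norm of $H\otimes1$.

Apply Lemma 3.1(c) to $N=M_t$ and $\xi^{(m)}$, use (3.1), and let $m\to\infty$. Since $\xi$ is vacuum on $M\supset M_t$, this gives
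$$S(\varepsilon)\le I_\xi(M_t)+\langle\log\Delta_t\otimes1\rangle_\xi .$$
The first term is at most $I(t)$ by Lemma 4.3. Next, $(J\otimes J)\xi=\xi$ and $J(\log\Delta)J=-\log\Delta$, so $\langle\log\Delta\otimes1\rangle_\xi=0$. By (4.2) and Proposition 4.4,
$$S(\varepsilon)\le I(t)+2\pi\sinh t\;E(\varepsilon)\le I(t)+4(1+e^t)\big(I(t)-I(\varepsilon)\big).$$
This is the stated inequality. The last assertion follows from Lemma 4.1. ∎

## 5. Proof of the area law

### 5.1 Repeated reflection

**Proposition 5.1.** *Suppose $Z(\beta)<\infty$ for all $\beta>0$. Then for all $\varepsilon,\beta>0$ and $0<L\le1$,*
$$S(\varepsilon)\le I(L)+e\,\beta E(\varepsilon)+2L\log Z(\beta).$$

*Proof.* Say that a unit vector $\psi\in\mathcal H\otimes\mathcal K$ has *width $w\ge0$* if it is vacuum on $M_w$ and vacuum on $M_{-w}'$. We require nothing of the joint state on these two algebras. The vector $\xi_\varepsilon$ has width $0$, because it is vacuum on $M$ and fixed by $J\otimes J$.

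Given $\psi$ of width $w$, we construct $\tilde\psi$ of width $2w+L$ such that
$$\mathcal E(\tilde\psi)\le2e^{w+L}\mathcal E(\psi),\qquad \mathsf S(\tilde\psi)\ge2\,\mathsf S(\psi)-I(L).\tag{5.1}$$
Put $\psi'=(V(w+L)\otimes1)\psi$. It is vacuum on $M_{2w+L}$ and on $M_L'$. Let $\varphi$ be its state on $M\bar\otimes B(\mathcal K)$, and define
$$\tilde\psi=\varphi^{1/2}\in\mathcal H\otimes(\mathcal K\otimes\overline{\mathcal K}).$$

*Width.* The vector $\tilde\psi$ is vacuum on $M_{2w+L}\subset M$. It is fixed by the modular conjugation, so it is also vacuum on $JM_{2w+L}J=M_{-2w-L}'$.

*Energy.* For a unit vector $k\in\mathcal K$, the vector $\psi'\otimes\bar k$ induces $\varphi$. Lemma 4.2 and (4.1) give the first inequality in (5.1).

*Entropy.* Lemma 4.3 gives $I_{\psi'}(M')\le I(L)$. By Lemma 3.1(b) and (a),
$$\mathsf S(\tilde\psi)\ge I_{\psi'}(M)=2\,\mathsf S(\psi)-I_{\psi'}(M')\ge2\,\mathsf S(\psi)-I(L).$$

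Now iterate from $\psi_0=\xi_\varepsilon$. The vector $\psi_j$ has width $(2^j-1)L$. Choose $m\ge0$ with $\frac12<2^mL\le1$. Since $\sum_{j<m}2^jL\le1$, (5.1) yields
$$\mathcal E(\psi_m)\le e\,2^mE(\varepsilon),\qquad \mathsf S(\psi_m)\ge2^m\big(S(\varepsilon)-I(L)\big).$$
The Gibbs variational principle for the reduced state on $\mathcal H$ says that $\mathsf S(\psi_m)\le\beta\mathcal E(\psi_m)+\log Z(\beta)$. Divide by $2^m$ and use $2^{-m}<2L$. ∎

### 5.2 The upper bound

Assume (1.1). Put $Q(\varepsilon)=I(\varepsilon)-I(2\varepsilon)$, and let $0<\varepsilon\le\frac12$. Proposition 4.4 gives $\varepsilon E(\varepsilon)\le3\,Q(\varepsilon/2)$.

Use Proposition 5.1 with $L=2\varepsilon$ and $\beta=\theta\varepsilon$, where $\theta=2^{-n}/18$. Since $I\le S$,
$$Q(\varepsilon)\le9\theta\,Q(\varepsilon/2)+4b\,\theta^{-n}\varepsilon^{1-n}.$$
For $u(\varepsilon)=\varepsilon^{n-1}Q(\varepsilon)$ this reads
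$$u(\varepsilon)\le\tfrac14u(\varepsilon/2)+4b\,\theta^{-n}.$$
Lemma 4.1 gives $u(\varepsilon)\le b/\varepsilon$, so $4^{-k}u(2^{-k}\varepsilon)\to0$. Iterating, we obtain
$$Q(\varepsilon)\le\tfrac{16}3\,\theta^{-n}\,b\,\varepsilon^{1-n}.\tag{5.2}$$

We have $I(\frac12)\le\log Z(1)\le b$, and therefore
$$I(\varepsilon)\le b+\sum_{j\ge0:\ 2^j\varepsilon\le1/2}Q(2^j\varepsilon).$$
By (5.2) this is at most $C_d\,b\,\varepsilon^{1-n}$ if $n>1$, and at most $C_d\,b\log(1/\varepsilon)$ if $n=1$. Theorem B and (5.2) give
$$S(\varepsilon)-I(\varepsilon)\le12\,Q(\varepsilon/2)\le C_d\,b\,\varepsilon^{1-n}.$$
Since $\varepsilon\ge(R-r)/R$, all the upper bounds in Theorem A follow.

### 5.3 The lower bound

Following Hollands and Sanders [HS], we place many entangled pairs across the gap. Take $R=1$ and $g=1-r\le\frac1{10}$.

- If $d\ge3$, choose unit vectors $e_j$ at mutual distance at least $5g$. Take the pairs of balls of radius $g$ centred at $(r-2g)e_j$ and $(1+2g)e_j$.
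- If $d\le2$, take the pairs of intervals $(1-2\ell,1-\ell)$ and $(1+\ell,1+2\ell)$, with $\ell=3^jg\le\frac12$ and $j\ge0$.

In both cases we get $N\ge c_d\Lambda$ pairs. All $2N$ regions are disjoint. Each pair is the image of one fixed pair under a translation, rotation and dilation. Let $A_0,B_0$ be the local algebras of that fixed pair.

Choose unital copies $\mathfrak a\subset A_0$ and $\mathfrak b\subset B_0$ of $M_2(\mathbb C)$. For a state on $\mathfrak a\otimes\mathfrak b$, let $I_c$ be the coherent information: the entropy on $\mathfrak b$ minus the entropy on $\mathfrak a\otimes\mathfrak b$. It is at most the mutual information. By strong subadditivity it is convex in the state and superadditive over pairs.

Some vector in $\mathcal H$ induces a Bell state on $\mathfrak a\otimes\mathfrak b$. By Reeh–Schlieder there is a contraction $v\in A_0$, with $p=\|v\Omega\|^2>0$, such that $p^{-1/2}v\Omega$ has $I_c\ge\frac12\log2$.

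Transport these data to $\mathfrak a_j,\mathfrak b_j,v_j$. Inside $\mathcal A(O_r)$, perform the $N$ commuting measurements with Kraus operators $v_j$ (success) and $(1-v_j^*v_j)^{1/2}$ (failure). Let $p_X$ be the probability that $X$ is the set of successes, and let $\omega_X$ be the resulting state. By monotonicity and the chain rule, $I(r,R)$ is at least the average mutual information of $\bigotimes_{j\in X}\mathfrak a_j$ and $\bigotimes_{j\in X}\mathfrak b_j$ in the state $\omega_X$. Hence
$$I(r,R)\ge\sum_j\sum_{X\ni j}p_X\,I_c(\omega_X|_{\mathfrak a_j\otimes\mathfrak b_j}).$$
By locality, $\sum_{X\ni j}p_X\omega_X=\omega(v_j^*\cdot v_j)$ on $\mathfrak a_j\otimes\mathfrak b_j$. Convexity now gives $I(r,R)\ge\frac12Np\log2$. This completes the proof of Theorem A. ∎

## 6. Finiteness under modular nuclearity

Theorem C follows from (2.3) and the next result, by inserting two radii between $r$ and $R$.

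**Theorem 6.1.** *Let $A_1\subset A_2\subset A_3\subset A_4$ be von Neumann algebras on $\mathcal H$ with a common cyclic and separating unit vector $\Omega$. Put $j_k(x)=\Delta_{A_k}^{1/4}x\Omega$. Suppose $j_{k+1}|_{A_k}$ is nuclear for $k=1,2,3$. Then $\varphi(a\otimes b)=\langle\Omega,ab\Omega\rangle$ defines a normal state on $A_1\bar\otimes A_4'$, and $\mathsf S(\varphi^{1/2})<\infty$.*

We will approximate $\varphi^{1/2}$, with squared error $O(\delta)$, by vectors whose Schmidt rank has logarithm $O(\delta^{-3/4}\log^2\delta^{-1})$. This suffices because $\frac34<1$.

### 6.1 Square roots

Polynomials were used to bound ranks of purifications of matrices in [DSPC]. Here the relevant operator is unbounded, so we approximate a rescaled resolvent instead. Let $\|\zeta\|_\pi$ denote the projective norm of a bipartite vector, that is, the sum of its Schmidt coefficients.

**Lemma 6.2.** *Let $0<\delta\le\frac12$. Let $\sigma=\sigma_A\otimes\sigma_B$ be a faithful normal positive functional on $A\bar\otimes B$ with $\sigma(1)\le C_0$. Let $\chi=\sigma^{1/2}x\sigma^{1/2}$, where $x=\sum a_i\otimes b_i$ is a finite sum with*
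$$\delta\le x\le K:=3\delta^{-1/2},\qquad\sum\|a_i\|\|b_i\|\le\delta^{-C_0}.$$
*Then there is $\zeta\in L^2(A)\otimes L^2(B)$ with*
$$\|\zeta-\chi^{1/2}\|^2\le C\delta,\qquad\log\|\zeta\|_\pi\le C\delta^{-3/4}\log^2\delta^{-1},$$
*where $C$ depends only on $C_0$.*

*Proof.* In this proof $\xi=\sigma^{1/2}$ and $\Delta=\Delta_\sigma$. Thus $\xi$ is a product vector and each $\Delta^{is}$ is a product unitary.

*Step 1: smoothing.* Fix a Schwartz probability density $f$ whose Fourier transform is supported in $[-1,1]$. Put
$$y=\int f(s)\,\Delta^{i\delta^2s}x\Delta^{-i\delta^2s}\,ds,\qquad\chi_1=\sigma^{1/2}y\sigma^{1/2}.$$
Then $\delta\le y\le K$. The operator $y$ increases $\|\cdot\|_\pi$ by a factor at most $\delta^{-C_0}$, and it moves spectral supports for $\log\Delta$ by at most $\delta^{-2}$.

We have $u^2e^{u/2}\le4(1+e^u)$ and $\|\Delta^{1/2}x\xi\|=\|x\xi\|$. With Hölder's inequality these give
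$$\|\chi_1-\chi\|\le\|\xi\|\,\|\Delta^{1/4}(y-x)\xi\|\le C\delta^2\|(\log\Delta)\Delta^{1/4}x\xi\|\le C\delta^2K .$$
By Powers–Størmer it is enough to approximate $\chi_1^{1/2}$.

*Step 2: the resolvent.* Let $\Theta=\Delta_{\chi_1,\sigma}$. On the core $(A\bar\otimes B)\xi$,
$$\|\Theta^{1/2}a\xi\|^2=\chi_1(aa^*)=\langle\Delta^{1/2}a\xi,\,y\Delta^{1/2}a\xi\rangle .$$
So $\Theta=\Delta^{1/2}y\Delta^{1/2}$ as closed forms on the domain of $\Delta^{1/2}$. In particular $\Theta\xi=\Delta^{1/2}y\xi$ has norm at most $K\|\xi\|$.

For $t>0$ put
$$c_t=t^{1/2}(t+\Delta)^{-1/2},\qquad s_t=\Delta^{1/2}(t+\Delta)^{-1/2},\qquad X_t=c_t^2+s_tys_t .$$
Since $c_t^2+s_t^2=1$, we have $\delta\le X_t\le K$. As forms, $t+\Theta=(t+\Delta)^{1/2}X_t(t+\Delta)^{1/2}$. Hence $t(t+\Theta)^{-1}=c_tX_t^{-1}c_t$, and
$$\chi_1^{1/2}=\Theta^{1/2}\xi=\frac1\pi\int_0^\infty(1-c_tX_t^{-1}c_t)\,\xi\,\frac{dt}{\sqrt t}.\tag{6.1}$$
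The vector in the integrand is $(t+\Theta)^{-1}\Theta\xi$. So the range $t>\delta^{-2}$ contributes at most $CK\delta\le C\delta^{1/2}$ in norm.

*Step 3: the polynomial.* With $\mathsf T_m$ the Chebyshev polynomial, put
$$q(v)=\mathsf T_m\Big(\frac{K+\delta-2v}{K-\delta}\Big)\Big/\mathsf T_m\Big(\frac{K+\delta}{K-\delta}\Big),\qquad p(v)=\frac{1-q(v)}v .$$
On $[\delta,K]$ we have $|q|\le2e^{-2m\sqrt{\delta/K}}$. So for some $m\le C\delta^{-3/4}\log\delta^{-1}$ we get $|p(v)-1/v|\le\delta^2$ there. Since $q(0)=1$ and all roots of $q$ lie in $[\delta,K]$, the absolute values of the coefficients of $p$ sum to at most $(1+1/\delta)^m$.

Define
$$\zeta=\frac1\pi\int_0^{\delta^{-2}}\big(1-c_t\,p(X_t)\,c_t\big)\xi\,\frac{dt}{\sqrt t}.$$
By (6.1), $\|\zeta-\chi_1^{1/2}\|\le C\delta^{1/2}$.

*Step 4: the projective norm.* Every vector that occurs in computing $c_tp(X_t)c_t\xi$ has $\log\Delta$-spectrum in $[-m\delta^{-2},m\delta^{-2}]$. As functions of $\log\Delta$, the operators $c_t$ and $s_t$ are bounded by $1$, and so are their first derivatives.

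Multiply these functions by a trapezoidal cutoff equal to $1$ on that interval. The results have Sobolev $H^1$-norm $O(\sqrt m/\delta)$, so their Fourier transforms have $L^1$-norm $O(\sqrt m/\delta)$, uniformly in $t$. Since $\Delta^{is}$ preserves $\|\cdot\|_\pi$, each application of $c_t$, $s_t$ or $y$ increases this norm by a factor at most $\delta^{-C}$. Therefore $\|\zeta\|_\pi\le\delta^{-Cm}$. ∎

### 6.2 A positivity-preserving cutoff

Assume the hypotheses of Theorem 6.1, and let $\omega$ be the vector state of $\Omega$. The maps $j_{k+1}|_{A_k}$ are normal. So in a nuclear decomposition we may replace each functional by its normal part, and then split it into four positive functionals. This gives
$$j_{k+1}(x)=\sum_l\psi_{k,l}(x)\,\eta_{k,l}\qquad(x\in A_k),$$
where $\psi_{k,l}\ge0$ is normal and $\|\eta_{k,l}\|=1$. Put $\psi_k=\sum_l\psi_{k,l}$, and fix $\nu<\infty$ with $\psi_k(1)\le\nu$ for $k=1,2,3$. From now on constants depend only on $\nu$, and $0<\delta\le\frac12$.

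The contraction in the next lemma is modelled on the smoothing lemma of Datta and Renner [DR].

**Lemma 6.3.** *For $k=2,3$ there are contractions $G_k\in A_k$ and $Y_k\in B(\mathcal H)$ with*
$$\|G_k\Omega-\Omega\|^2\le\nu\delta,\qquad Y_kj_k(x)=j_{k+1}(G_k^*xG_k)\quad(x\in A_k),\qquad\|Y_k\|_{\rm HS}^2\le\nu/\delta .$$

*Proof.* Work in $L^2(A_k)$, with $\Omega=\omega^{1/2}$. Put $\tau=\omega+\delta\psi_k$. Since $\omega\le\tau$, there is a contraction $G\in A_k$ with $G\tau^{1/2}=\omega^{1/2}$. Then $\tau(G^*\cdot G)=\omega$, and
$$\|(1-G)\omega^{1/2}\|^2\le\|(1-G)\tau^{1/2}\|^2=\|\tau^{1/2}-\omega^{1/2}\|^2\le\nu\delta .$$
As $\omega(G^*\cdot G)\le\omega$, the operator $Y_k$ exists and is a contraction by (2.2).

We also have $\psi_k(G^*\cdot G)\le\delta^{-1}\omega$. So $\psi_{k,l}(G^*\cdot G)=\omega^{1/2}m_l\,\omega^{1/2}$, where $m_l\ge0$, $\sum m_l\le\delta^{-1}$ and $\sum\omega(m_l)\le\nu$. Consequently
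$$Y_kj_k(x)=\sum_l\langle j_k(m_l),j_k(x)\rangle\,\eta_{k,l}.$$
The vectors $j_k(m_l)$ lie in the natural cone, so their inner products are nonnegative. For a finite set $F$, put $m_F=\sum_{l\in F}m_l$. Then
$$\Big\|\sum_{l\in F}|\eta_{k,l}\rangle\langle j_k(m_l)|\Big\|_{\rm HS}^2\le\|j_k(m_F)\|^2\le\delta^{-1}\omega(m_F).$$
So the series converges in Hilbert–Schmidt norm, with the stated bound. ∎

### 6.3 Proof of Theorem 6.1

Put $A=A_1$ and $B=A_4'$. Identify $\mathcal H$ with $L^2(B)$, so that $\Omega=\omega_B^{1/2}$. Let $\iota:L^2(B)\to L^1(B)$ be the positive contraction
$$\iota(\eta)=\omega_B^{1/4}\eta\,\omega_B^{1/4},\qquad\text{that is,}\qquad\iota(\eta)(b)=\langle\Delta_{A_4}^{-1/4}b^*\Omega,\eta\rangle .$$
Then $\omega(ab)=\iota(j_4(a))(b)$ for $a\in A_4$ and $b\in B$. Hence $\varphi=\sum_l\psi_{3,l}|_A\otimes\iota(\eta_{3,l})$ is normal. Its GNS space is $\mathcal H$, which therefore embeds in $L^2(A\bar\otimes B)$ as a left module.

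*Step 1: a nearby positive functional.* The vector $\Omega'=G_2G_3\Omega$ satisfies $\|\Omega'-\Omega\|^2\le4\nu\delta$. Let $\varphi'$ be the functional it induces on $A\bar\otimes B$. By (2.4),
$$\|\varphi'^{1/2}-\varphi^{1/2}\|^2\le8\nu\delta.\tag{6.2}$$
Put $Y=Y_3Y_2$. Since $G_2$ and $G_3$ commute with $B$, Lemma 6.3 gives $\varphi'(a\otimes b)=\iota(Yj_2(a))(b)$. Thus
$$\varphi'=\sum_l\psi_{1,l}\otimes\iota(Y\eta_{1,l}).$$
Moreover $\|Y\|_{\rm HS}^2\le\nu/\delta$, and the trace norm of $Y$ is at most $\nu/\delta$.

*Step 2: order bounds.* For a Hilbert–Schmidt operator $X$ on $\mathcal H$ define
$$\varphi_X=\sum_l\psi_{1,l}\otimes\iota(\operatorname{Re}X\eta_{1,l}),$$
where $\operatorname{Re}\eta=\frac12(\eta+\eta^*)$ in $L^2(B)$. Since $\varphi'$ is hermitian, $\varphi'=\varphi_Y$.

Let $(e_i)$ be an orthonormal basis of $\mathcal H$ as a real Hilbert space. Put $y_i=\operatorname{Re}Xe_i$ and $h_X=(\sum y_i^2)^{1/2}$. Then $\|h_X\|^2\le2\|X\|_{\rm HS}^2$.

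For real $t_i$ with $\sum t_i^2\le1$, Cauchy–Schwarz gives $(\sum t_iy_i)^2\le h_X^2$. The square root is operator monotone, so $\pm\operatorname{Re}X\eta\le h_X$ for every unit vector $\eta$. Therefore
$$\pm\varphi_X\le\psi_1\otimes\iota(h_X).\tag{6.3}$$
Expanding each $\eta_{1,l}$ in the basis also gives
$$\varphi_X=\sum_if_i\otimes\iota(y_i),\qquad\pm f_i\le\psi_1,\qquad\pm\iota(y_i)\le\iota(h_X).\tag{6.4}$$
If $X$ has rank at most $N$, the basis can be chosen so that at most $2N$ terms are nonzero.

*Step 3: finite rank.* Write $Y=X+X'$, where $X$ keeps the $N=\lceil\delta^{-4}\rceil$ largest singular values. Then
$$\|X\|_{\rm HS}^2\le\nu/\delta,\qquad\|X'\|_{\rm HS}\le\frac{\nu}{\delta\sqrt N}\le\nu\delta .$$
Define
$$\sigma=(\omega_A+\psi_1)\otimes\big(\omega_B+\delta^{1/2}\iota(h_X)+\delta^{-1}\iota(h_{X'})\big),\qquad\chi=\varphi_X+2\delta\sigma .$$
The functional $\sigma$ is faithful, and $\sigma(1)\le C$. By (6.3), $\pm\varphi_X\le\delta^{-1/2}\sigma$ and $\pm\varphi_{X'}\le\delta\sigma$. Since $\varphi_X+\varphi_{X'}=\varphi'\ge0$, we obtain
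$$\delta\sigma\le\chi\le3\delta^{-1/2}\sigma,\qquad\|\chi-\varphi'\|\le C\delta .$$
By (6.4), $\chi=\sigma^{1/2}x\sigma^{1/2}$ with
$$x=2\delta+\sum_{i\le2N}a_i\otimes b_i,\qquad\|a_i\|\le1,\quad\|b_i\|\le\delta^{-1/2}.$$
So Lemma 6.2 applies. Together with (6.2) and Powers–Størmer, it yields a vector $\zeta$ with
$$\|\zeta-\varphi^{1/2}\|^2\le C\delta,\qquad\log\|\zeta\|_\pi\le C\delta^{-3/4}\log^2\delta^{-1}.$$

*Step 4: the entropy.* Let $\lambda_1\ge\lambda_2\ge\cdots$ be the squared Schmidt coefficients of $\varphi^{1/2}$. Truncating $\zeta$ to Schmidt rank $m$ changes it by at most $\|\zeta\|_\pi^2/m$ in squared norm. Take $\delta=2^{-k}$, $k\ge1$. By the Eckart–Young theorem there are increasing integers $m_k$ with
$$\log m_k\le Ck^22^{3k/4},\qquad\sum_{i>m_k}\lambda_i\le C2^{-k}.$$
Hence
$$\sum_i\lambda_i\log i\le\log m_1+C\sum_k2^{-k}\log m_{k+1}<\infty .$$
Positivity of the relative entropy of $(\lambda_i)$ with respect to the distribution $6/(\pi^2i^2)$ gives
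$$\mathsf S(\varphi^{1/2})\le2\sum_i\lambda_i\log i+\log\frac{\pi^2}6<\infty.\qquad∎$$
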